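\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bD}{\mathbb D}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fF}{\mathfrak F}
\newcommand{\oF}{\overline F}
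\newcommand{\oN}{\overline N}
\newcommand{\hY}{\widehat{\mathcal Y}}
\newcommand{\slc}{\mathrm{slc}}
\DeclareMathOperator{\Supp}{Supp}

\title[Toroidal compactifications as moduli of stable pairs]
{Toroidal compactifications of moduli of K3 surfaces\\ as moduli of stable pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $d\ge1$ we construct a toroidal compactification of the moduli
space of polarized K3 surfaces of degree $2d$ which is isomorphic to a
compactification by KSBA stable pairs $(X,cR)$. No normalization is taken.
The fan can be chosen regular and finer than any given fan. The boundary
surfaces are obtained from $K$-trivial slc surfaces by blowing up smooth
points and attaching planes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F_{2d}$ be the coarse moduli space of K3 surfaces $X$ with ADE
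singularities and a primitive ample line bundle $L$, $L^2=2d$. The period
map identifies it with an arithmetic quotient $\Gamma\backslash\bD$ of
dimension $19$. Every admissible fan $\fF$ therefore gives a toroidal
compactification $\oF_{2d}^{\fF}$ \cite{AMRT}, and every semifan gives a
semitoric one \cite{Loo}. These spaces are normal and their local structure
can be read from the cones. Their construction, however, attaches no
surface to a point at infinity.

Stable pairs have the opposite virtues. By a \emph{canonical choice of
divisor} $R\in|\nu L|$ we mean a relative effective Cartier divisor on the
universal surface over the whole moduli stack. Let $c>0$ be a rational
number for which all the pairs $(X,cR)$ are klt. We write
$\oF_{2d}^{\slc}(cR)$ for the closure of this set of pairs, with its reduced
structure, in the coarse moduli space of KSBA stable pairs \cite{Kol}. Each
of its points is a surface with a divisor, but little is known about its
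local structure. Alexeev, Engel and Thompson asked whether the two
constructions can agree.

\begin{question}[{cf. \cite[Question 1.1]{AET}}]\label{que}
Is $\oF_{2d}^{\slc}(cR)$ a toroidal compactification for some choice of
$cR$? Which surfaces then lie over the boundary?
\end{question}

The known answers concern an infinitesimal coefficient $c=\epsilon$, and they
hold after normalization. Their prototype is Alexeev's theorem on abelian
varieties and the second Voronoi fan \cite{Ale}. For $d=1$ and the
ramification divisor, the main theorem of \cite{AET} says that the
normalization of $\oF_2^{\slc}(\epsilon R)$ is semitoric. The semifan is not
a fan, and the normalization map is not injective. For elliptic K3 surfaces,
Alexeev, Brunyate and Engel obtained toroidal normalizations \cite{ABE}. The
closest general result is due to Alexeev and Engel \cite{AE}: in every
degree, the compactification defined by the rational curve divisor has a
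semitoric normalization. Isomorphisms between toroidal and stable pair
compactifications are known for some ball quotients \cite{GKS}, where no fan
has to be chosen. As far as we know, none has been found for any $F_{2d}$.

We prove that such an isomorphism exists in every degree.

\begin{theorem}\label{thm:main}
Let $d\ge1$ and let $\fF_0$ be any admissible fan for $F_{2d}$. There exist
a regular projective refinement $\fF$ of $\fF_0$, a canonical choice of
divisor $R$, and a rational number $c>0$, such that all the pairs $(X,cR)$
are klt and the identity of $F_{2d}$ extends to an isomorphism
\[
\oF_{2d}^{\fF}\xrightarrow{\ \sim\ }\oF_{2d}^{\slc}(cR).
\]
In particular, this stable pair compactification is normal, and it is the
quotient of a smooth projective variety by a finite group.
\end{theorem}

\begin{theorem}\label{thm:fibers}
The data in Theorem~\ref{thm:main} can be chosen so that every boundary
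surface has the following form. Take a Gorenstein slc surface $Y$ with
$\omega_Y\simeq\cO_Y$, blow up finitely many distinct smooth points, and glue
a plane $\bP^2$ along a line to each exceptional curve. There are no planes
in Type II, and there is at least one in Type III. If $R_Y$ is the image of
the divisor on $Y$, then $(Y,\epsilon R_Y)$ is stable for $0<\epsilon\ll1$.
\end{theorem}

\begin{remark}
Our coefficient is not infinitesimal. It lies beyond the range used in
\cite{AET,AE}, in which all limits are $K$-trivial. We do not decide whether
the normalization can also be removed within that range. Nor do we compute
the fan or the multiple $\nu$ in any degree.
\end{remark}

Here is the idea of the proof. Given a family of surfaces over a toroidal
compactification, one would like to take for $R$ a general ample divisor on
the total space. This is not allowed, because $R$ must miss the triple points
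of the fibers, and these sweep out complete varieties of dimension $18$. So
$R$ has to come from a contraction of the total space which collapses those
varieties. We show that the resulting moduli map is an embedding as soon as
every fiber has one point where the contraction is a local isomorphism.

We first collapse the triple points by means of a toric blowup centered on
them. The model for this step is the quotient of a toric variety by a
subtorus \cite{KSZ}: one perturbs the moment polytope until the projection
contracts none of its edges. The perturbation is arranged so that each Type
III fiber acquires a component without moduli. A general point of such a
component moves in a complete family of smooth points, and deformation to the
normal cone along this family produces the planes. The polarization on the
planes is governed by boundary divisors $\psi_\alpha$ on the base. These
divisors create new walls in the fan, and each new wall must in turn be
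detected by one of them. We meet this circular requirement by solving a
piecewise linear fixed point equation.

Section~\ref{sec:comp} fixes conventions and proves the embedding criterion.
Section~\ref{sec:family} modifies the family of \cite{AE} so that it is
toroidal along the triple points. Sections~\ref{sec:subdiv}
and~\ref{sec:fan} contain the polyhedral geometry. The stable surfaces are
built in Section~\ref{sec:models}, and the theorems follow in
Section~\ref{sec:proofs}. The ground field is $\bC$.

\section{Compactifications of $F_{2d}$}\label{sec:comp}

\subsection{Toroidal compactifications}\label{sec:tor}

Let $\Gamma$ be the group of isometries of the K3 lattice which fix a
primitive vector of square $2d$ and preserve $\bD$. Inside the orthogonal
complement of this vector, each primitive isotropic line $I$ gives a lattice
$N=I^\perp/I$ of signature $(1,18)$. A \emph{fan} is a $\Gamma$-admissible
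collection of fans on the rational closures of the positive cones of these
lattices. Points of positive norm, and cones containing such points, have
\emph{Type III}. The null rays have \emph{Type II}. A \emph{wall} is a cone
of dimension $18$.

For $m\ge3$ the principal congruence subgroup $\Gamma(m)$ is neat, and its
translation lattice at $I$ is $mN$. Let $S=S(\fF,m)$ be the toroidal
compactification of $S^\circ=\Gamma(m)\backslash\bD$, with boundary $\Delta$.
For $G=\Gamma/\Gamma(m)$ we have $S/G=\oF_{2d}^{\fF}$. The universal K3
surface pulls back to a $G$-equivariant family over $S^\circ$.

The fan is \emph{projective} if there is a $G$-invariant effective divisor
$A$ with support $\Delta$ such that $-A$ is ample over the Baily--Borel
compactification. Call a fan \emph{good} if it is regular, projective, and
refines the second barycentric subdivision of some fan. Every fan has a good
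refinement, see \cite{AMRT} and \cite[Ch.~9]{Pin}. In a good fan no two rays
of a cone are $\Gamma$-equivalent, every Type III cone has a Type III ray,
and the closed star of a Type III ray contains at most one null ray.

For a good fan we always take $m$ so divisible that these closed stars inject
into the cone complex $\Sigma=\Gamma(m)\backslash\fF$. Then $S$ is smooth and
projective, and $\Delta$ has simple normal crossings. A cone $\tau$ defines a
stratum $O_\tau$ with closure $D_\tau$. If $\tau$ has Type III, then $D_\tau$
is a smooth projective toric variety which maps to a point of the
Baily--Borel compactification. The union of these $D_\tau$ is the \emph{Type
III locus}. The maps $S(\fF',m')\to S(\fF,m)$ given by refining the fan and
raising the level are log crepant, and they are finite away from the Type III
locus. Raising the level extracts roots of order $m'/m$ from the local
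equations of the boundary components.

We identify a $\bQ$-divisor supported on $\Delta$ with a function on
$|\Sigma|$. The function is linear on cones, and its values at the primitive
ray generators are the coefficients of the divisor. For a Type III ray
$\rho$, the divisor $-\psi$ is nef, ample, or numerically trivial on $D_\rho$
exactly when $\psi$ is respectively concave, strictly concave, or linear
across every wall containing $\rho$. All piecewise linear (PL) functions on
cone complexes below are continuous, homogeneous and rational.

\subsection{Stable pairs}

Stable surface pairs $(X,cR)$ with fixed coefficient and volume form a proper
Deligne--Mumford stack with projective coarse space \cite[Ch.~8]{Kol}. The
divisor $R$ need not be reduced. In a family it is a relative Cartier divisor
near the generic points of its fibers.

All our surfaces will be Gorenstein. A flat family of them is \emph{locally
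stable} if its fibers are slc. We use the following criterion
\cite[4.54--4.56]{Kol}. A morphism $f\colon\cX\to S$ to a smooth variety is
locally stable if and only if $(\cX,f^*D)$ is slc for every locally defined
simple normal crossing divisor $D$ on $S$. In that case $\cX$ is normal if
the generic fiber is. Consequently, a projective crepant birational
modification of such a normal $\cX$ is again locally stable over $S$.

Our starting point is the following consequence of the main theorems of
Alexeev and Engel. See also \cite[\S3.4]{AET} for the moduli stack involved.

\begin{theorem}[\cite{AE}]\label{thm:AE}
For every $d$ there are a canonical choice of divisor $R^{\rm rc}$ and a fan
$\fF$ such that the identity of $F_{2d}$ extends to a morphism
$\oF_{2d}^{\fF}\to\oF_{2d}^{\slc}(\epsilon R^{\rm rc})$, where
$0<\epsilon\ll1$. The target parameterizes Gorenstein surfaces with trivial
dualizing sheaf and an ample Cartier divisor.
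\end{theorem}

\subsection{A criterion for embedding}

The next proof records a map to projective space by its hyperplane sections,
as in the rigidification of stable maps in \cite{FP}.

\begin{proposition}\label{prop:criterion}
Let $f\colon\cX\to S$ be a locally stable family of connected Gorenstein
surfaces, with $\cX$ and $S$ normal projective varieties. Let
$h\colon\cX\to T$ be a birational morphism to a projective variety, finite on
each fiber $X_s$. Let a finite group $G$ act compatibly on $\cX$, $S$ and
$T$. Assume that:
\begin{enumerate}
\item[(a)] $h$ maps the set of all $0$-dimensional lc centers of all fibers
to a finite set;
\item[(b)] every $h(X_s)$ meets the open set $T^\circ$ over which $h$ is an
isomorphism.
\end{enumerate}
Then there are a relative Cartier divisor $\cR$, pulled back from $T/G$, and
a rational $c>0$ such that $(\cX,c\cR)\to S$ is a family of stable pairs
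whose moduli map is a closed immersion of $S/G$ into the coarse moduli space.
The pair $(X_s,cR_s)$ is klt whenever $X_s$ is.
\end{proposition}

\begin{proof}
\emph{The divisor.} Embed $T/G\subset\bP^k$ by composing any embedding with a
Veronese map of degree greater than $\dim S$. Let
$\bar h\colon\cX\to\bP^k$ be the resulting map. For a hyperplane $H$, write
$H_s$ for its pullback to $X_s$.

A curve in $T/G$ imposes more than $\dim S$ conditions on hyperplanes. So,
for a closed subset $V\subset\cX$ and general $H$, no $H_s$ contains a
positive-dimensional component of $V\cap X_s$. Apply this to $\cX$ and to the
non-smooth locus of $f$, and use (a). We find that for $H$ in a dense open
set, every $H_s$ is a Cartier divisor containing no lc center of $X_s$. The
log canonical thresholds of these $H_s$ are positive, and they take finitely
many values by Noetherian induction. Let $\epsilon_0>0$ be a rational lower
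bound. Taking for $V$ a hyperplane section, we also see that for a general
pair $H,H'$ the divisors $H_s,H'_s$ never have a common component.

Choose general linear forms $\ell_0,\dots,\ell_k$. Let $H_1,\dots,H_r$
consist of the hyperplanes $\ell_j=0$, the hyperplanes $\ell_0+\ell_j=0$ for
$j>0$, and further general hyperplanes. Any two form a general pair, and at
most $3k+1$ of them pass through a point. Choose $p$ larger than the
multiplicity of any component of any $H_{i,s}$, and so large that $[p,2p]$
contains distinct primes $p_1,\dots,p_r$. Put
\[
\cR=\sum_i p_i\,\bar h^*H_i,\qquad c=\frac{\epsilon_0}{4p(3k+1)}.
\]
At each point, the coefficients $cp_i$ of the divisors through it add up to
at most $\epsilon_0/2$. By convexity $(X_s,cR_s)$ is slc, and it is klt if
$X_s$ is. Since $c\sum p_i\ge r\epsilon_0/(12k+4)$, the divisor
$K_{\cX/S}+c\cR$ is relatively ample if $r$ was chosen large enough.

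\emph{Recovering the hyperplane sections.} Let $\cM$ be the image of $S$ in
the moduli stack, a reduced closed substack. Its coarse space $M$ is the
reduced image of $S$ in the coarse moduli space. Let $U\to\cM$ be an \'etale
chart, with family $(X,R)\to U$. The divisors $\bar h^*H_i$ define a map from
$S\times_{\cM}U$ to the $r$-th fiber power of the scheme of relative
effective Cartier divisors on $X/U$. Its reduced image $\widetilde U$ is
proper and surjective over $U$. It is also injective over $U$, because a
component of a fiber $R_u$ belongs to the $i$-th divisor exactly when its
multiplicity is divisible by $p_i$.

We claim that $\widetilde U\to U$ is unramified. Since $\widetilde U$ is
reduced, the equality $\sum p_iH_i=R$ holds over it near the generic points
of the fibers of $R$. A vertical tangent vector is thus a first order
deformation of the $H_{i,u}$ in a fixed surface $X_u$ which generically
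preserves $\sum p_iH_{i,u}$. At a generic point of $H_{i,u}$ it has an
equation $z+\varepsilon z'$, with $\varepsilon^2=0$, such that
$(z+\varepsilon z')^{p_i}\in(z^{p_i})$. This forces $z'\in(z)$. So the
corresponding section of the normal bundle of $H_{i,u}$ vanishes generically.
It is then zero, because $H_{i,u}$ is Cohen--Macaulay.

Hence $\widetilde U\to U$ is a surjective closed immersion, and so an
isomorphism. The divisors $H_i$ are therefore defined over $U$ itself.

\emph{Recovering the point of $S/G$.} The bundles $\cO_X(H_i)$ agree on every
fiber and $U$ is reduced, so they agree locally on $U$. Let $s_j,s'_j$ be
sections defining the divisors which come from $\ell_j$ and $\ell_0+\ell_j$.
For $j>0$, the sections $s_0,s_j$ are independent on every fiber, and
$s_j'=y_js_0+z_js_j$ there for nonzero constants $y_j,z_j$. These constants
are regular functions on $U$, as one sees by evaluating along two \'etale
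local sections of $X\to U$ on which $s_j/s_0$ has different values. Thus
\[
\big[\,s_0:(z_1/y_1)s_1:\dots:(z_k/y_k)s_k\,\big]
\]
is a morphism $X\to\bP^k$, independent of all choices. Under any isomorphism
$(X_u,R_u)\simeq(X_s,R_s)$ it agrees with $\bar h$. Since $X$ is reduced, it
factors through $T/G$.

By (b), the preimage of $T^\circ/G$ meets every fiber of $X\to U$, so it has
sections \'etale locally on $U$. Compose such a section with the morphism
$T^\circ/G\to S/G$ induced by $f\circ h^{-1}$. The result sends $u$ to the
class of $s$ whenever $(X_u,R_u)\simeq(X_s,R_s)$. These local morphisms agree
on closed points, so they glue to a morphism $\cM\to S/G$, which factors
through $M$. It is a left inverse of the moduli map $S/G\to M$, which is
therefore a closed immersion.
\end{proof}

\section{A toroidal model of the universal family}\label{sec:family}

The family below is a weak form of a multiparameter Kulikov model, cf.\
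\cite{Eng}. We need its toroidal structure only at the deepest points of the
fibers.

\begin{proposition}\label{prop:family}
There are a good refinement of $\fF_0$, a level, and a $G$-equivariant
projective locally stable extension $f\colon\cY\to S$ of the universal family,
with $\omega_{Y_s}\simeq\cO_{Y_s}$ for all $s$, such that the following hold.
\begin{enumerate}
\item The $0$-dimensional lc centers of the fibers form a closed set
$Z\subset\cY$.
\item Analytically near a point of $Z$, and compatibly with the boundaries,
$f$ is the product of a toric morphism of affine simplicial toric varieties
with the identity of a polydisc.
\item Each connected component $W$ of $Z$ maps isomorphically to some
$D_\tau$ of Type III. Near $W$, the divisor $f^*\Delta$ consists of the
$f^*D_\rho$ for $\rho$ in the link of $\tau$, and of $\bQ$-Cartier prime
divisors $V_1,\dots,V_r$ with intersection $W$. There are two cases:
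\begin{align*}
r=3,&\quad \tau=\rho, & f^*D_\rho&=V_1+V_2+V_3;\\
r=4,&\quad \tau=\rho_1+\rho_2, & f^*D_{\rho_1}&=V_1+V_2,\quad
f^*D_{\rho_2}=V_3+V_4.
\end{align*}
Every Type III ray occurs in the first case.
\item There are a $G$-invariant ample $\bQ$-divisor $\cL$ and an effective
$\bQ$-Cartier divisor $B$ with support $f^{-1}(\Delta)$ such that $\cL+B$ is
numerically trivial on $Z$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the family of Alexeev and Engel.} Take a good fan refining
$\fF_0$ and the fan of Theorem~\ref{thm:AE}. Then $S$ maps to the coarse
space of the stack of $K$-trivial stable pairs, and $S^\circ$ maps to the
stack. Locally the stack is $[U/H]$ with $H$ finite. Near a point of $\Delta$
the map from $S^\circ$ gives an $H$-torsor on a product of discs and
punctured discs. This torsor becomes trivial if the level is multiplied by
$|H|$. The resulting map to $U$ extends over $\Delta$, since $S$ is normal
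and $U\to U/H$ is finite. The extensions are unique because the stack is
separated. So at a sufficiently divisible level we have a $G$-equivariant
family $f\colon(\cX,\epsilon\cR^{\rm rc})\to S$.

The following facts hold for this family and for its pullbacks to finer good
fans and higher levels. The pair $(\cX,f^*\Delta)$ is lc. Hence a divisor
over $\cX$ centered in $f^{-1}(\Delta)$ has discrepancy $\ge0$ for $\cX$.
Equality holds exactly for the lc places of $(\cX,f^*\Delta)$ which have
multiplicity one in $f^*\Delta$. The open set $\cX^\circ=f^{-1}(S^\circ)$ is
terminal. Indeed, the generic fiber is smooth, and $(\cX^\circ,f^*D)$ is plt
for every smooth hypersurface germ $D$ by inversion of adjunction. Finally,
the generic fiber has Picard rank one and the fibers over $S^\circ$ are
integral. So every Weil divisor on $\cX^\circ$ is $\bQ$-linearly equivalent
to a multiple of $\cR^{\rm rc}$ plus a pullback from $S^\circ$. In particular
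$\cX^\circ$ is $\bQ$-factorial.

\emph{Step 2: the model $\cY$.} Let $\cW\to\cX$ be an equivariant projective
log resolution of $(\cX,f^*\Delta)$. Its boundary consists of the exceptional
divisors and the preimage of $\Delta$. Let $f\colon\cK\to\Sigma$ be the map
of cone complexes. The log discrepancy for $(\cX,f^*\Delta)$ is a nonnegative
function on $\cK$, linear on cones. Its zero set is a subcomplex $\cK^0$,
whose rational rays are the lc places. None of these rays maps to zero. After
a barycentric subdivision, no two points of a cone of $\cK$ are
$G$-equivalent.

We now argue as in weak semistable reduction \cite{AK}. Pass to a good
refinement of the fan in which the image of each cone of $\cK^0$ is a union
of cones, and cut $\cK$ by the preimages of the new cones. Make $\cK$
simplicial by star subdivisions at its rays, one $G$-orbit at a time. Every
ray of $\cK^0$ now maps onto a ray. Multiply the level by a common multiple
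of the multiplicities in $f^*\Delta$ of the corresponding divisors, and
normalize. We keep the notation, with $\cX$ replaced by its pullback.

The new $\cW$ is toroidal with simplicial cones, and the rays of any cone lie
in distinct $G$-orbits. By Step 1, $K_{\cW/\cX}$ is effective, and its
support consists of the boundary divisors whose rays are not in $\cK^0$. The
quotient $\cW/G$ with its branch divisor is a $\bQ$-factorial klt pair. Run
the minimal model program with scaling for this pair over $\cX/G$
\cite{BCHM}, and let $\cY$ be the normalization of the result in the function
field of $\cW$. By the negativity lemma the program contracts all of
$K_{\cW/\cX}$, and it does not change the complement of this divisor.

So $\cY\to\cX$ is crepant. By Step 1 it is an isomorphism over $S^\circ$. The
family $f\colon\cY\to S$ is locally stable with $K$-trivial fibers, and every
$G$-invariant divisor on $\cY$ is $\bQ$-Cartier. The lc centers of
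$(\cY,f^*\Delta)$ are the birational transforms $W_\kappa$ of the strata of
the cones $\kappa\in\cK^0$. The center $W_\kappa$ maps onto $D_{f(\kappa)}$.
Otherwise, near a general point of its image we could add to $\Delta$ a
transverse smooth hypersurface containing this image, contradicting local
stability.

\emph{Step 3: local structure.} We use \cite[18.22]{K92} and
\cite[Prop.~34]{dFKX}. If the reduced boundary of an lc pair contains $j$
$\bQ$-Cartier divisors through a subvariety, with no common components, then
the subvariety has codimension at least $j$. If the codimension is $j$, then
at its generic point the pair is an abelian quotient of a simple normal
crossing pair with exactly these $j$ branches.

Let $\kappa\in\cK^0$, $\tau=f(\kappa)$ and $k=\dim\kappa-\dim\tau$. Let
$s\in D_\tau$, and let $C$ be a component of $W_\kappa\cap Y_s$. Then
$\dim C\ge2-k$. Complete $\Delta$ at $s$ to a system $D$ of $19$ coordinate
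hyperplanes. The lc pair $(\cY,f^*D)$ has $19+k$ $\bQ$-Cartier boundary
divisors through $C$. They are the $G$-orbits of the divisors given by the
rays of $\kappa$, and the pullbacks of the hyperplanes not containing
$D_\tau$. Hence $\dim C=2-k$, and at a general point of $C$ the pair is a
diagonal abelian quotient of a normal crossing pair. We may assume that the
group contains no reflections. Since $f^*D$ is reduced, the coordinates of
$S$ pull back to units times products of disjoint sets of coordinates. The
units can be absorbed into the coordinates.

Thus, at a general point of $C$, the morphism $f$ is toroidal and
$W_\kappa\to D_\tau$ is smooth. If $s\in O_\tau$, the cone of this chart is
$\kappa$, with the same lattice as at the generic point of $W_\kappa$.

Define $Z$ as the union of the $W_\kappa$ with $k=2$. For these, $C$ is a
point, so we have proved (2).

\emph{Step 4: lc centers of fibers.} By (2), the points of $Z$ are lc centers
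of their fibers. We prove the converse by comparing volumes. Fibers over
$S^\circ$ are canonical, so let $s\in O_\tau$ with $\tau\ne0$. Take a general
arc through $s$ which meets each branch of $\Delta$ transversally. Its
monodromy invariant $\lambda$ is the sum of the primitive generators of
$\tau$, whatever $s$ is.

Let $\mathrm{Sk}_s$ be the essential skeleton of the resulting degeneration
\cite{NX}. It is the complex of lc places of the total space over the arc,
with boundary $Y_s$. After base change it is the dual complex of a Kulikov
model, so it is a sphere in Type III and a segment in Type II. Its lattice
volume depends only on $\lambda$. Indeed, for a Kulikov model with monodromy
invariant $\lambda$, the number of triple points in Type III is $\lambda^2$,
and the number of double curves in Type II is the divisibility of $\lambda$;
see \cite{FS} and \cite[\S3]{AE}.

For each $\kappa\in\cK^0$ over $\tau$ and each component $C$ of
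$W_\kappa\cap Y_s$, the points of $\mathrm{Sk}_s$ with center $C$ form a copy
of the open polytope $\kappa^\circ\cap f^{-1}(\lambda)$, by Step 3. These
polytopes are disjoint. For general $s\in O_\tau$ they cover $\mathrm{Sk}_s$,
by generic smoothness applied to the strata of a log resolution.

The fibers of $W_\kappa\to D_\tau$ are equidimensional and generically
reduced. So the number of their components cannot drop under specialization.
For every $s\in O_\tau$, the polytopes of top dimension therefore account for
the whole volume of $\mathrm{Sk}_s$. Now let $z$ be a $0$-dimensional lc
center of $Y_s$. The points of $\mathrm{Sk}_s$ centered at $z$ form a
nonempty open set, which must meet one of these polytopes. Hence $z$ is one
of the components $C$, and $z\in Z$. This proves (1).

The same description shows that cones with $k=2$ lie only over Type III
cones, and that there is one over every Type III cone. A minimal cone with
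$k=2$ has three rays over one ray, or two rays over each of two rays. For
such a cone, $W_\kappa\to D_\tau$ is finite and \'etale by Step 3. It is an
isomorphism because $D_\tau$ is simply connected. The local structure shows
that these $W_\kappa$ are disjoint and gives the rest of (3).

\emph{Step 5: the polarization.} By Step 1, an ample divisor on $\cY$ is
$\bQ$-linearly equivalent to the sum of a multiple of $\cR^{\rm rc}$, a
pullback from $S$, and a divisor $B_1$ supported in $f^{-1}(\Delta)$. Here we
pull $\cR^{\rm rc}$ back to $\cY$. The divisor $B_1$ is ample over $\cX$, and
after averaging it is $G$-invariant. Let $\Lambda$ be the pullback to $S$ of
an invariant ample divisor on the Baily--Borel compactification. For
$0<\eta\ll1\ll a\ll a'$ the divisor
\[
\cL=\cR^{\rm rc}+\eta B_1-af^*A+a'f^*\Lambda
\]
is ample, and $B=af^*A-\eta B_1$ is effective with full support. The divisor
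$\cR^{\rm rc}$ misses $Z$, since points of $Z$ map to lc centers of fibers of
$\cX$. The divisor $\Lambda$ is numerically trivial on the Type III locus.
This proves (4).
\end{proof}

\section{Subdivisions at the triple points}\label{sec:subdiv}

Fix the family of Proposition~\ref{prop:family}, and let $W\simeq D_\tau$ be
a component of $Z$. The space $\oN=N_\bR/\bR\tau$ carries the complete fan of
$W$. The cone complex of $\cY$ along $W$ is
\[
\cC_W=\bR_{\ge0}^r\times\oN,
\]
and we write its points as $(x,w)$. Boundary divisors near $W$ are functions
on $\cC_W$. The coordinate $x_i$ is the divisor $V_i$. A toric divisor on $W$
is a function of $w$, and we regard it as the corresponding combination of
the $f^*D_\rho$.

The map $f\colon\cC_W\to|\Sigma|$ has as its image the closed star of $\tau$.
It records $w$ together with $t=x_1+x_2+x_3$ if $r=3$, and together with
$x_1+x_2$ and $x_3+x_4$ if $r=4$. Its general fibers are triangles or
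rectangles. The \emph{slope} $\bar\mu$ of a linear form $\mu(x)$ is its
restriction to the plane parallel to these fibers.

\subsection{A piecewise linear function}

Let $Q$ be the polytope of $\cL|_W$, and let $\sigma_q\subset\oN$ be the
normal cone of a nonempty face $q$. For a vertex $p$, let $\beta_p$ and
$\gamma_{p,i}$ be the toric $\bQ$-divisors which vanish on $\sigma_p$ and are
$\bQ$-linearly equivalent to $\cL|_W$ and $-V_i|_W$ respectively. For a face
$q$, define $\beta_q$ and $\gamma_q=(\gamma_{q,1},\dots,\gamma_{q,r})$ by
averaging over its vertices. Then
\[
\beta_q(w)=\max_{b\in Q}\langle b,w\rangle-\langle b_q,w\rangle,
\]
where $b_q$ is the average of the vertices of $q$. The function $\beta_q$ is
nonnegative and vanishes exactly on $\sigma_q$. As $\gamma_q$ also vanishes
there, there is a constant $C_0$ with
\begin{equation}\label{eq:gamma}
|\gamma_q|\le C_0\,\beta_q.
\end{equation}

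Next we choose a set $\Pi$ of linear forms in $x$. If $r=4$, let
$\Pi=\{x_1,\dots,x_4\}$. If $r=3$, fix an integer $k$ larger than the number
of pairs of faces of any of the polytopes $Q$. Put $v_j=j/(3k)$ and
\[
\Pi=\{(1-2v_j)x_i+v_j^2\,t\ :\ 0\le j\le k,\ 1\le i\le3\}.
\]
In both cases $\Pi$ is symmetric and contains the $x_i$, and its slopes are
nonzero and distinct. Let $\phi=\min_{\mu\in\Pi}\mu$, a function on $\bR^r$.

For $r=3$ and $1\le j\le k$, put $u_j=(v_{j-1}+v_j)/2$ and
$y_j=(u_j,u_j,1-2u_j)$. We call the $y_j$ and their permutations the
\emph{corners}. The values $\phi(y_j)$ are distinct and lie in $(0,1)$. At a
corner $y$ exactly four forms attain the minimum; call this set $\Pi_y$. The
differences of these forms span the $2$-dimensional space of forms vanishing
at $y$. Since $t(y)\ne0$, no nonzero form in this space has slope zero.

Let $a_0,\dots,a_{18}\in(0,1)$ be rational numbers, write $a_q=a_{\dim q}$,
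and let $n$ be a positive integer. For each \emph{index} $(q,\mu)$, with $q$
a face and $\mu\in\Pi$, define
\begin{equation}\label{eq:P}
P_{q,\mu}(x,w)=n\beta_q(w)+a_q\,\mu\big(x+\gamma_q(w)\big),
\qquad E=\min_{q,\mu}P_{q,\mu}.
\end{equation}
As divisors, the $x_i+\gamma_{q,i}$ are $\bQ$-linearly trivial on $W$. Hence
\begin{equation}\label{eq:equiv}
P_{q,\mu}|_W\sim_\bQ n\cL|_W .
\end{equation}
We use the same $k$, $a_j$ and $n$ for all $W$, so the construction is
$G$-equivariant.

\begin{definition}
The \emph{active set} at a point of $\cC_W$ is the set of indices with
$P_{q,\mu}=E$ there. For $r=3$, a \emph{marked set} is a set of indices of
the form $\alpha=\{q\}\times\Pi_y$, with $y$ a corner. A marked set remembers
its component $W$.
\end{definition}

\begin{lemma}\label{lem:PL}
For suitable $a_j$ and all sufficiently large $n$, the following hold.
\begin{enumerate}
\item All $P_{q,\mu}$ are nonnegative on $\cC_W$, and $E\le x_i$ for all $i$.
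Moreover $E>0$ where all $x_i>0$.
\item At a point where all $x_i>0$, distinct active indices have distinct
slopes $a_q\bar\mu$.
\item If $r=3$, every fiber of $\cC_W\to|\Sigma|$ with $t>0$ contains a point
whose active set is a marked set.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $q,q'$ be incomparable faces and $q''$ the smallest face containing both.
The midpoint of $b_q$ and $b_{q'}$ is in the relative interior of $q''$. So
it is a convex combination of $b_{q''}$, with some weight $\vartheta>0$, and
of vertices. The same relation holds among the functions $\beta$. Choose the
numbers $1-a_j$ to increase so fast that always
\[
\tfrac12(a_q+a_{q'})>\vartheta a_{q''}+(1-\vartheta)a_0 .
\]
This is an open condition. So we may also require that
$a_i\bar\mu=a_j\bar\mu'$ only if $i=j$ and $\mu=\mu'$.

Say that $q$ is \emph{$\delta$-minimal at $w$} if $\beta_q(w)+a_q$ is within
$\delta$ of its minimum over all faces. By the inequality above, there is
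$\delta>0$ such that the $\delta$-minimal faces at any $w$ form a chain.
Decrease $\delta$ so that
\begin{equation}\label{eq:delta}
2\delta<|a_i-a_{i'}|\cdot|\phi(y_j)-\phi(y_{j'})|
\quad\text{for } i\ne i',\ j\ne j'.
\end{equation}
Put $F_q=\min_\mu P_{q,\mu}$ and $F_q^0=n\beta_q(w)+a_q\phi(x)$. By
\eqref{eq:gamma}, there is $C_1$ independent of $n$ such that on $\cC_W$
\begin{equation}\label{eq:error}
|F_q-F_q^0|\le C_1\beta_q\le (C_1/n)\,F_q^0 .
\end{equation}

(1) The lower bounds follow from \eqref{eq:error}. For any $w$ there is a
vertex $p$ with $w\in\sigma_p$, and then $P_{p,x_i}(x,w)=a_0x_i$. This gives
the upper bound. It also shows that $\min_qF_q^0\le\phi(x)$.

(2) With $w'=nw/\phi(x)$ we have $F_q^0=\phi(x)(\beta_q(w')+a_q)$. For large
$n$, \eqref{eq:error} shows that a face minimizing $F_q$ is $\delta$-minimal
at $w'$. So the faces occurring in active indices form a chain. Two active
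indices with equal slopes have the same form $\mu$ and faces of the same
dimension. Hence they coincide.

(3) Normalize $t=1$ and fix $w$. Suppose that for every $j$ there are two
$\delta$-minimal faces $q\ne q'$ at $nw/\phi(y_j)$. They are comparable, so
$a_q\ne a_{q'}$, and
\[
\big|\,n(\beta_q-\beta_{q'})(w)+(a_q-a_{q'})\phi(y_j)\,\big|\le\delta .
\]
By the choice of $k$, the same pair occurs for two values of $j$. This
contradicts \eqref{eq:delta}. So there are a corner $y$ and a face $q$ with
\[
F_q^0(y,w)\le1,\qquad
F^0_{q'}(y,w)>F_q^0(y,w)+\delta\phi(y)\quad\text{for all }q'\ne q.
\]
The first inequality and \eqref{eq:gamma} give $\gamma_q(w)=O(1/n)$. Hence
the point $x=(1+\sum_i\gamma_{q,i}(w))y-\gamma_q(w)$ lies in the given fiber
and is within $O(1/n)$ of $y$, uniformly in $w$. For large $n$, the second
inequality and \eqref{eq:error} show that $q$ is the only face minimizing
$F_q(x,w)$. Since $x+\gamma_q(w)$ is a positive multiple of $y$, the active
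set is $\{q\}\times\Pi_y$.
\end{proof}

Let $\mathfrak b$ be the ideal sheaf which is $\sum_i\cO(-lV_i)$ near each
$W$ and is trivial outside $Z$, for a fixed divisible $l$. Choose $n_0$ so
that $\mathfrak b\otimes\cO(ln_0\cL)$ is globally generated. From now on we
fix $n>n_0$ as in Lemma~\ref{lem:PL}.

\subsection{An open cover of the positive cone}

Let $\alpha=\{q\}\times\Pi_y$ be a marked set, lying over the ray $\rho$. Let
$U_\alpha\subset|\Sigma|$ be the image of the set of points of $\cC_W$ with
active set $\alpha$.

\begin{lemma}\label{lem:cover}
Over each point of $U_\alpha$ there is exactly one point with active set
$\alpha$, and all its $x_i$ are positive. There is a $G$-equivariant family
of PL functions $e_\alpha\ge0$ on $|\Sigma|$ such that
$U_\alpha=\{e_\alpha>0\}$ and, on $U_\alpha$, the function $e_\alpha$ is a
minimum of finitely many linear forms on $N_\bR$. The set $U_\alpha$ lies in
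the open star of $\rho$. The union of all the $U_\alpha$ is the set of Type
III points.
\end{lemma}

\begin{proof}
For $\lambda=(t,w)$ in the closed star of $\rho$, put
\[
t'=t+\textstyle\sum_i\gamma_{q,i}(w),\qquad x(\lambda)=t'y-\gamma_q(w).
\]
This is the only $x\in\bR^3$ with sum $t$ at which the four functions $P_j$,
$j\in\alpha$, agree. Write $P_\alpha$ for their common value. The divisor
$t'$ is numerically trivial on $D_\rho$, so $t'$ is a linear form on $N_\bR$.
The differences $\beta_{q'}-\beta_q$ and $\gamma_{q'}-\gamma_q$ are linear
too. It follows from \eqref{eq:P} that for every index $j$ the function
\[
l_j(\lambda)=P_j(x(\lambda),w)-P_\alpha
\]
is linear on $N_\bR$. Put $e_\alpha=\max(0,\min_{j\notin\alpha}l_j)$ on the
closed star.

Suppose that $e_\alpha(\lambda)>0$. Taking $j=(q,\mu)$ with $\mu\notin\Pi_y$
gives $t'>0$, and so $P_\alpha>0$. Taking a vertex $p$ with $w\in\sigma_p$
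gives $a_0x_i(\lambda)\ge P_\alpha>0$. Thus $(x(\lambda),w)$ lies in $\cC_W$
and has active set $\alpha$, and $t>0$. Conversely, $e_\alpha$ is clearly
positive on $U_\alpha$. Since $e_\alpha$ vanishes where $t=0$, it extends by
zero to $|\Sigma|$. The last assertion follows from Lemma~\ref{lem:PL}(3) and
Proposition~\ref{prop:family}(3).
\end{proof}

\section{The fan}\label{sec:fan}

\begin{proposition}\label{prop:fan}
Every $G$-invariant subdivision of $\Sigma$ has a good refinement $\Sigma'$
carrying a $G$-equivariant family of effective boundary $\bQ$-divisors
$\psi_\alpha$ such that:
\begin{enumerate}
\item as a function, $\psi_\alpha$ is positive exactly on $U_\alpha$;
\item $-\psi_\alpha$ is nef on $\Supp\psi_\alpha$;
\item for every point $s$ of the Type III locus there is an $\alpha$ such
that $s\in\Supp\psi_\alpha$, and $-\psi_\alpha$ is ample on every component
of $\Supp\psi_\alpha$ through $s$.
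\end{enumerate}
\end{proposition}

\begin{proof}
Let $e=\max_\alpha e_\alpha$. It is positive exactly at the Type III points.
Choose a good refinement $\Sigma_1$ of the given subdivision on whose cones
the functions $e$, $e_\alpha$ and $\min(2^je_\alpha,e)$, $0\le j\le4$, are
linear. Let $C_\alpha^j$ be the union of the maximal cones of $\Sigma_1$ on
which $2^je_\alpha\ge e$. The sets $C_\alpha^0$ cover $|\Sigma|$, and the
Type III points of $C^j_\alpha$ lie in $U_\alpha$. At such a point
$2^{j+1}e_\alpha>e$. So for $j\le3$ we have:
\begin{itemize}
\item[$(*)$] A maximal cone of any refinement of $\Sigma_1$ which has a Type
III point in $C_\alpha^j$ is contained in $C_\alpha^{j+1}$.
\end{itemize}

Consider a $G$-invariant refinement of $\Sigma_1$ with an equivariant family
of functions $\psi_\alpha\ge0$, linear on its cones. Say that it has
\emph{depth $j$} if each $\psi_\alpha$ is positive exactly on $U_\alpha$,
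concave across all walls meeting $U_\alpha$, and strictly concave across all
facets of the maximal cones in $C_\alpha^j$. It suffices to find a good
refinement of depth $1$. Indeed, (1) and (2) are then clear. For (3), let
$s\in O_\tau$ and take $\alpha$ with $\tau\subset C_\alpha^0$. By $(*)$,
$\psi_\alpha$ is strictly concave across every wall containing a Type III ray
of $\tau$.

\emph{Step 1: a projective refinement of depth $3$.} Let $A$ be the function
which makes $\Sigma_1$ projective. It is strictly concave across all walls.
For each $\alpha$, with ray $\rho$ of $\Sigma$, choose a linear form
$l_\alpha$ such that on the closed star of $\rho$ the function $A+l_\alpha$
vanishes on the null ray, if there is one, and is positive at all other
nonzero points. This is possible. If the null ray is spanned by $v$, first
arrange the vanishing at $v$. Then add a large multiple of the form
$(v,\cdot)$, which is positive on the open positive cone. If there is no null
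ray, take a large multiple of any form positive on the star. By averaging,
the $l_\alpha$ can be chosen equivariantly.

Let $A_\alpha$ be linear on the cones of $\Sigma_1$, equal to $A+l_\alpha$ on
this closed star, and zero on the rays outside it. It vanishes on all null
rays. So $0\le A_\alpha\le C_2e$ for a rational constant $C_2$. Put
$K=32C_2$, and let $\delta>0$ be a rational number with
$2\delta\cdot\#\{\alpha\}\le1$. We solve the equation
\begin{equation}\label{eq:fixed}
\theta=\delta\sum_\alpha\min(A_\alpha+\theta,\ Ke_\alpha).
\end{equation}
For a collection $J$ of marked sets, put
\[
\theta_J=\frac{\delta}{1-\delta|J|}
\Big(\sum_{\alpha\in J}A_\alpha+K\sum_{\alpha\notin J}e_\alpha\Big),
\qquad \theta=\min_J\theta_J .
\]
The inequality $\theta\le\theta_J$ is equivalent to
$\theta\le\delta\sum_{\alpha\in J}(A_\alpha+\theta)
+\delta K\sum_{\alpha\notin J}e_\alpha$. At each point it is an equality for
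some $J$. This proves \eqref{eq:fixed}. Taking for $J$ all marked sets gives
$0\le\theta\le C_2e$.

Take $\delta$ so small that every $A+\theta_J$ is strictly concave across the
walls of $\Sigma_1$. Let $\Sigma_2$ be obtained by dividing each cone of
$\Sigma_1$ into the domains of linearity of $\theta$. It is projective, and
$A+\theta$ is strictly concave across all its walls. Define
\[
\psi_\alpha=\min(A_\alpha+\theta,\ Ke_\alpha).
\]
These functions are concave on each cone of $\Sigma_1$. By \eqref{eq:fixed}
their sum is linear on each cone of $\Sigma_2$, so each of them is. The
function $\psi_\alpha$ is positive exactly on $U_\alpha$, and there it is the
minimum of two locally concave functions. On $C_\alpha^4$ we have
$A_\alpha+\theta\le2C_2e\le Ke_\alpha$. So $\psi_\alpha=A+\theta+l_\alpha$ on
$C_\alpha^4$, and the depth is $3$ by $(*)$.

\emph{Step 2: a simplicial refinement of depth $2$.} We use the following
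observation twice. Suppose that a refinement has depth $j+1$, and that we
refine it further. Suppose also that we have an equivariant family of
functions $\zeta_\alpha\ge0$ such that:
\begin{itemize}
\item $\zeta_\alpha$ is concave on the old cones and linear on the new ones;
\item it vanishes on the old rays and outside $C_\alpha^{j+1}$;
\item on each old maximal cone in $C_\alpha^j$, its domains of linearity are
exactly the new maximal cones.
\end{itemize}
Then $\psi_\alpha+\eta\zeta_\alpha$ has depth $j$ for small $\eta>0$. Indeed,
at an old wall either $\zeta_\alpha$ vanishes on both sides or $\psi_\alpha$
is strictly concave, and at the other walls the bend is that of
$\eta\zeta_\alpha$.

Let $\Sigma_3$ be the barycentric subdivision of $\Sigma_2$. For a given
$\alpha$, perform only the star subdivisions at the barycenters of those
cones of dimension $\ge2$ which have a Type III point in $C_\alpha^2$, in
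order of decreasing dimension. This set of cones is closed under passing to
larger cones. So the result is coarser than $\Sigma_3$, and it agrees with
$\Sigma_3$ on $C_\alpha^2$. Let $\zeta_\alpha$ be the sum of the total
transforms of the exceptional divisors, with rapidly decreasing positive
coefficients which depend only on the dimension of the cone. By $(*)$ it is
supported in $C_\alpha^3$. So $\Sigma_3$ has depth $2$.

\emph{Step 3: a regular refinement of depth $1$.} For a cone $\tau$ of
$\Sigma_3$, let $p_\tau\colon|\Sigma_3|\to\tau$ be the map which is linear on
cones, fixes the rays of $\tau$, and kills all other rays. We construct
compatible regular projective subdivisions $\tau^{\rm reg}$ of the cones,
such that for each face $\tau'\subset\tau$ the map $p_{\tau'}$ sends cones of
$\tau^{\rm reg}$ into cones of $(\tau')^{\rm reg}$.

Proceed by induction on $\dim\tau$. Cut $\tau$ by the preimages under the
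$p_{\tau'}$ of the subdivisions of its proper faces. This subdivision is
projective. On a proper face $\tau''$ it is $(\tau'')^{\rm reg}$, because
$p_{\tau'}=p_{\tau'\cap\tau''}$ there. Make it regular by star subdivisions
which keep all regular cones \cite[Thm.~11.1.9]{CLS}. The stabilizer of a
cone fixes it pointwise, so the choices can be made $G$-equivariantly. Call
the result $\Sigma'$.

For a maximal cone $\sigma$ of $\Sigma_3$, choose equivariantly a concave
function $\xi_\sigma$ on $\sigma$ which vanishes on its rays and whose
domains of linearity give $\sigma^{\rm reg}$. The function
$\xi_\sigma\circ p_\sigma$ is concave on the cones of $\Sigma_3$ and linear
on those of $\Sigma'$. It vanishes on every cone having fewer than two rays
in common with $\sigma$. The sum over all $\sigma$ shows that $\Sigma'$ is
projective, hence good. Let $\zeta_\alpha$ be the sum over
$\sigma\subset C_\alpha^1$. It is supported in $C_\alpha^2$ by $(*)$. So
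$\Sigma'$ has depth $1$.
\end{proof}

\section{Construction of the stable models}\label{sec:models}

\subsection{Contracting the triple points}

Divide the cones of each $\cC_W$ into the domains of linearity of $E$. Choose
a $G$-invariant subdivision of $\Sigma$ in which the image of each resulting
cone is a union of cones, and apply Proposition~\ref{prop:fan} to it. This
gives a good fan $\fF$, the fan of Theorem~\ref{thm:main}. Let
$S'=S(\fF,m')$ for a sufficiently divisible multiple $m'$ of $m$, with
boundary $\Delta'$ and group $G'$. We pull the $\psi_\alpha$ back to $S'$.
There they are Cartier, and they keep the properties in
Proposition~\ref{prop:fan}.

By Lemma~\ref{lem:PL}(1), for divisible $l$ the ideal $\sum_j\cO(-lP_j)$
defined near $W$ has zero set $W$. These ideals therefore glue to an ideal on
$\cY$. Let $\cY'$ be the normalized blowup of its inverse image on
$\cY\times_SS'$. We have equivariant maps
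\[
f'\colon\cY'\to S',\qquad \pi\colon\cY'\to\cY .
\]
The function $E$ is an effective $\bQ$-Cartier divisor on $\cY'$ with support
$\pi^{-1}(Z)$.

Along $\pi^{-1}(W)$ the morphism $f'$ is toroidal. Its cones are the
intersections of the cones of the subdivided $\cC_W$ with the preimages of
the cones of $\Sigma'$. Each of them maps onto a cone of $\Sigma'$. So rays
map onto rays, and $f'^*\Delta'$ is reduced when $m'$ is sufficiently
divisible. It follows that $\cY'\to\cY\times_SS'$ is crepant, and
\[
K_{\cY'}+f'^*\Delta'=\pi^*(K_\cY+f^*\Delta).
\]
Thus $f'$ is a locally stable family of $K$-trivial surfaces.

The \emph{active set} of a point $z\in\pi^{-1}(W)$ is the set of indices $j$
such that the effective divisor $P_j-E$ does not pass through $z$. It is
nonempty. It equals the active set in the relative interior of the cone of
the stratum containing $z$. Put
\[
\cH=n\pi^*\cL-E .
\]

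\begin{lemma}\label{lem:contraction}
The divisor $\cH$ is semiample and big. The birational contraction
$g\colon\cY'\to T'$ which it defines has the following properties.
\begin{enumerate}
\item Every curve contracted by $g$ lies over the Type III locus. Either it
is disjoint from $\pi^{-1}(Z)$, or it lies in $\pi^{-1}(Z)$ and the active
set is constant on it.
\item $g$ is finite on the fibers of $f'$.
\item $g$ maps the $0$-dimensional lc centers of all fibers to a finite set.
At each of them the active set has one element.
\item Over any open subset of $T'$, a $g$-nef Cartier divisor is
$g$-semiample.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $C\subset\cY'$ be an irreducible curve. If $C\subset\pi^{-1}(W)$, then
$\cH\cdot C=(P_j-E)\cdot C$ for every $j$, by \eqref{eq:equiv}. Some $P_j-E$
does not contain $C$, so $\cH\cdot C\ge0$. Equality holds exactly when each
$P_j-E$ contains $C$ or misses it, that is, when the active set is constant
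on $C$.

Since $E\le x_i$, the choice of $n_0$ shows that a multiple of
$n_0\pi^*\cL-E$ has no base points outside $\pi^{-1}(Z)$. So $\cH$ is big,
and
\begin{equation}\label{eq:nef}
\cH\cdot C\ge(n-n_0)\,\pi^*\cL\cdot C
\quad\text{if } C\not\subset\pi^{-1}(Z).
\end{equation}
Hence $\cH$ is nef. More precisely, let $M$ be a $\bQ$-Cartier divisor on
$\cY$ which is numerically trivial on $Z$. Then $a\cH+\pi^*M$ is nef and big
for $a\gg0$, and $\pi^*M$ has degree zero on every $\cH$-trivial curve.

The divisor $E+n\pi^*B=n\pi^*(\cL+B)-\cH$ is effective with support
$f'^{-1}(\Delta')$. So for small $\eta>0$ the pair
\[
(\cY',\Theta),\qquad \Theta=f'^*\Delta'-\eta(E+n\pi^*B),
\]
is klt. The divisor $K_\cY+f^*\Delta$ is numerically trivial on $Z$, by
adjunction to the toric varieties $W$. With Proposition~\ref{prop:family}(4),
this shows that $K_{\cY'}+\Theta=\eta\cH+\pi^*M$ for some $M$ as above. Thus
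$a\cH-(K_{\cY'}+\Theta)$ is nef and big for $a\gg0$. By the base point free
theorem \cite[Thm.~3.3]{KM}, $\cH$ is semiample. Also $K_{\cY'}+\Theta$ is
numerically $g$-trivial, so (4) follows from the relative version
\cite[Thm.~3.24]{KM}.

By \eqref{eq:nef}, a contracted curve which is not in $\pi^{-1}(Z)$ is mapped
by $\pi$ to a point outside $Z$. The map $\pi$ is finite away from the Type
III locus. This proves (1). A contracted curve in a fiber of $f'$ must then
lie over a point of $Z$. But $-E$ is positive on such a curve, and so is
$\cH$. This proves (2).

Outside $\pi^{-1}(Z)$ the fibers have no $0$-dimensional lc centers, by
Proposition~\ref{prop:family}(1). Inside, such a center lies in a stratum
whose cone has $2$-dimensional fibers over $|\Sigma|$. The active functions
agree on this cone, so they have equal slopes. By Lemma~\ref{lem:PL}(2) there
is only one. The set of points of $\pi^{-1}(W)$ with a given one-element
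active set is closed, and $\cH$ is numerically trivial on it. This proves
(3).
\end{proof}

\subsection{Complete families of smooth points}

\begin{lemma}\label{lem:points}
There is a finite $G'$-invariant set $\Xi\subset T'$ with the following data,
chosen equivariantly: for each $o\in\Xi$ a marked set $\alpha=\alpha(o)$, an
open neighborhood $T_o$, and functions $u,v$ on $T_o$. They satisfy:
\begin{enumerate}
\item All points of $g^{-1}(o)$ have active set $\alpha$.
\item The map $(f',u,v)\colon g^{-1}(T_o)\to S'\times\bA^2$ is \'etale.
\item In $g^{-1}(T_o)$, the set $\{u=v=0\}\cap\Supp f'^*\psi_\alpha$ is
$g^{-1}(o)$.
\item $-f'^*\psi_\alpha$ is $g$-semiample over $T_o$.
\item For every marked set $\alpha$ and every $s\in\Supp\psi_\alpha$, the
image $g(Y'_s)$ contains a point $o\in\Xi$ with $\alpha(o)=\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Omega_\alpha\subset\pi^{-1}(W)$ be the set of points with active set
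$\alpha$. It is a union of toroidal strata. It is also a union of fibers of
$g$, by Lemma~\ref{lem:contraction}(1) and the connectedness of these fibers.

By Lemma~\ref{lem:cover}, the cones of these strata map isomorphically to
cones of $\Sigma'$. The cones so obtained are exactly those whose relative
interior lies in $U_\alpha$. The isomorphisms respect the lattices, because
$\Sigma'$ is regular and $f'^*\Delta'$ is reduced. Hence $f'$ is smooth along
$\Omega_\alpha$, and $f'(\Omega_\alpha)=\Supp\psi_\alpha$. Looking at the
faces of these cones, we also get
\begin{equation}\label{eq:support}
\Omega_\alpha=\Supp f'^*\psi_\alpha
\quad\text{in a neighborhood of }\Omega_\alpha .
\end{equation}

Let $O\subset\Omega_\alpha$ be a stratum. On its closure $\overline O$ the
active sets are contained in $\alpha$. By \eqref{eq:equiv}, for divisible $l$
the four divisors $l(P_j-E)$, $j\in\alpha$, give sections $s_j$ of
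$\cO(l\cH)|_{\overline O}$. They have no common zero, so they define a map
$\chi\colon\overline O\to\bP^3$. The differences of the four $P_j$ span a
space of dimension two. So there is a nontrivial integral relation
$\sum c_jP_j=0$ with $\sum c_j=0$. The function $\prod s_j^{c_j}$ on $O$ is
the pullback of a unit on $W$, hence constant. Thus $\chi(O)$ lies in a
translate $\mathbb T$ of a $2$-dimensional subtorus of $\bP^3$.

Each component of a fiber $O\cap Y'_s$ is a $2$-dimensional torus. On it, the
ratios of the $s_j$ are constant multiples of characters, given by the
differences of the slopes of the $P_j$. These differences have rank two. So
the component is a finite \'etale cover of $\mathbb T$.

The maps $\chi$ and $g|_{\overline O}$ are both defined by multiples of
$\cH$, so they have the same Stein factorization
$\overline O\to\widetilde F$. Hence $F_O=g(\overline O)$ is a surface. Every
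component of every $O\cap Y_s'$ maps onto the preimage of $\mathbb T$ in
$\widetilde F$, by a finite unramified map. The finite map
$\widetilde F\to F_O$ is generically \'etale. So there is a smooth dense open
subset of $F_O$ over which every nonempty $O\cap Y'_s\to F_O$ is surjective
and \'etale.

Let $F$ be the union of the finitely many surfaces $F_O$, for all $\alpha$
and $O$. Choose a general point on each irreducible component of $F$, and let
$\Xi$ be the union of their $G'$-orbits. Each $o\in\Xi$ lies in some
$g(\Omega_\alpha)$. This defines $\alpha(o)$ and gives (1) and (5). Let $u,v$
be functions near $o$ which restrict to local coordinates on $F$ centered at
$o$. As $o$ is general, its stabilizer acts trivially on $F$ near $o$. So we
can average $u,v$ over the stabilizer and transport them along the orbit.

At every point of $g^{-1}(o)$, the map $f'$ is smooth and $u,v$ are
coordinates on its fiber. Since $g$ is proper, (2) holds for small $T_o$.
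Shrink $T_o$ so that \eqref{eq:support} holds on $g^{-1}(T_o)$ and so that
$o$ is the only common zero of $u,v$ on $F\cap T_o$. This gives (3). Finally,
a contracted curve in $g^{-1}(T_o)$ either misses $\Supp f'^*\psi_\alpha$ or
lies in it. So $-f'^*\psi_\alpha$ is $g$-nef over $T_o$ by
Proposition~\ref{prop:fan}(2), and (4) follows from
Lemma~\ref{lem:contraction}(4).
\end{proof}

\subsection{Attaching planes}\label{sec:planes}

On $g^{-1}(T_o)$ consider the ideal $(u,v)+\cO(-f'^*\psi_\alpha)$. Its zero
set is $g^{-1}(o)$. So these ideals define a $G'$-invariant ideal on $\cY'$
which is trivial outside $g^{-1}(\Xi)$. Let $\hY\to\cY'$ be its blowup, with
exceptional divisor $\cE$, and let $\hat f\colon\hY\to S'$ be the projection.

Let $t$ be a local equation of $\psi_\alpha$. By Lemma~\ref{lem:points}(2),
near $\cE$ the family $\hat f$ is \'etale locally the base change of
\[
\operatorname{Bl}_0\bA^3_{u,v,t}\longrightarrow\bA^1_t
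\]
along the flat map $t$. Therefore $\hat f$ is locally stable with Gorenstein
fibers. Its fiber over $s$ is obtained from $Y'_s$ by blowing up the finitely
many smooth points in $g^{-1}(\Xi)$ and attaching a plane along each
exceptional curve.

\begin{lemma}\label{lem:semiample}
For small rational $\eta>0$, the divisor $\cH-\eta\cE$ on $\hY$ is semiample.
It has degree zero on a curve $C$ if and only if
$\cH\cdot C=\cE\cdot C=0$.
\end{lemma}

\begin{proof}
Take $k$ divisible, and let $\mathfrak c$ be the ideal on $T'$ which equals
$(u^k,v^k)+g_*\cO(-kf'^*\psi_\alpha)$ near each $o\in\Xi$ and is trivial
elsewhere. By Lemma~\ref{lem:points}(4), its inverse image on $\cY'$ is
locally $(u^k,v^k,t^k)$. So its inverse image on $\hY$ is $\cO(-k\cE)$. Since
$\cH$ is the pullback of an ample divisor on $T'$, the divisor
$\cH-\eta_0\cE$ is semiample for some $\eta_0>0$. For $0<\eta<\eta_0$, the
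divisor $\cH-\eta\cE$ is a positive combination of this one and $\cH$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $h\colon\hY\to T$ be the contraction to a normal variety defined by
$\cH-\eta\cE$. It is $G'$-equivariant. We check the hypotheses of
Proposition~\ref{prop:criterion} for $\hat f$ and $h$.

A curve in a fiber of $\hat f$ on which $\cH$ is trivial is contracted in
$\cY'$, by Lemma~\ref{lem:contraction}(2). Then $\cE$ is negative on it. So
$h$ is finite on fibers.

Near the planes the fibers have only double normal crossings. So their
$0$-dimensional lc centers are those of the fibers of $f'$. By
Lemmas~\ref{lem:contraction}(3) and~\ref{lem:points}(1), these centers lie in
finitely many fibers of $g$, none of them over $\Xi$. Each such fiber is
contracted by $h$. This proves (a).

For (b), it suffices by Zariski's main theorem to find in each fiber a point
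through which no contracted curve passes. This will also show that $h$ is
birational. If $s$ is not in the Type III locus, any point will do, by
Lemma~\ref{lem:contraction}(1).

Let $s$ be in the Type III locus, and choose $\alpha$ by
Proposition~\ref{prop:fan}(3). By Lemma~\ref{lem:points}(5), the fiber over
$s$ has a plane lying over a point $o$ with $\alpha(o)=\alpha$. Take a point
$z$ of this plane off the double line. Suppose that a contracted curve $C$
passes through $z$. Then $\cH\cdot C=\cE\cdot C=0$, so $C$ lies over $o$. On
a neighborhood of the preimage of $o$, the Cartier divisor
$\hat f^*\psi_\alpha-\cE$ is effective and does not contain $z$. Hence
\[
\hat f^*\psi_\alpha\cdot C\ge\cE\cdot C=0 .
\]
On the other hand, $C$ is not in a fiber. So $\hat f(C)$ is a curve through
$s$ in $\Supp\psi_\alpha$, and $\psi_\alpha$ has negative degree on it by the
choice of $\alpha$. This contradiction proves (b).

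Proposition~\ref{prop:criterion} now gives a stable family
$(\hY,c\cR)\to S'$ whose moduli map embeds $S'/G'=\oF_{2d}^{\fF}$ as a closed
subvariety of the coarse moduli space.

None of our modifications changed the family over the interior. By the
Torelli theorem, its quotient by $G'$ is the coarse space of the universal
surface over the moduli stack of polarized K3 surfaces. The divisor $\cR$ is
pulled back from $T/G'$, so it defines a relative Cartier divisor on this
universal surface. Its class is a multiple of $L$ on a very general fiber,
and hence on all fibers. So it is a canonical choice of divisor $R$, and the
pairs $(X,cR)$ are klt. The image of the embedding is the closure of the set
of these pairs, which is $\oF_{2d}^{\slc}(cR)$. Finally, $\fF$ is a good
refinement of $\fF_0$, and $S'$ is smooth.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fibers}]
The fibers of $\hat f$ were described in Section~\ref{sec:planes}, with
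$Y=Y'_s$. The set $g^{-1}(\Xi)$ lies over the Type III locus, and it meets
every fiber over this locus by Proposition~\ref{prop:fan}(3) and
Lemma~\ref{lem:points}(5). The variety $\cY'$ is smooth along $g^{-1}(\Xi)$.
So the image of $\cR$ in $\cY'$ is a Cartier divisor. Its class is a positive
multiple of $\cH$, which is ample on the fibers, and it contains no component
or lc center of a fiber. Hence $(Y,\epsilon R_Y)$ is stable for
$0<\epsilon\ll1$.
\end{proof}

\begin{thebibliography}{BCHM10}

\bibitem[AK00]{AK} D.~Abramovich and K.~Karu, \emph{Weak semistable reduction
in characteristic $0$}, Invent. Math. \textbf{139} (2000), 241--273.

\bibitem[Ale02]{Ale} V.~Alexeev, \emph{Complete moduli in the presence of
semiabelian group action}, Ann. of Math. \textbf{155} (2002), 611--708.

\bibitem[ABE22]{ABE} V.~Alexeev, A.~Brunyate, and P.~Engel,
\emph{Compactifications of moduli of elliptic K3 surfaces: stable pair and
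toroidal}, Geom. Topol. \textbf{26} (2022), arXiv:2002.07127.

\bibitem[AE23]{AE} V.~Alexeev and P.~Engel, \emph{Compact moduli of K3
surfaces}, Ann. of Math. \textbf{198} (2023), arXiv:2101.12186.

\bibitem[AET23]{AET} V.~Alexeev, P.~Engel, and A.~Thompson, \emph{Stable pair
compactification of moduli of K3 surfaces of degree $2$}, J. Reine Angew.
Math. \textbf{799} (2023), arXiv:1903.09742.

\bibitem[AMRT10]{AMRT} A.~Ash, D.~Mumford, M.~Rapoport, and Y.-S.~Tai,
\emph{Smooth compactifications of locally symmetric varieties}, 2nd ed.,
Cambridge Univ. Press, 2010.

\bibitem[BCHM10]{BCHM} C.~Birkar, P.~Cascini, C.~Hacon, and J.~McKernan,
\emph{Existence of minimal models for varieties of log general type}, J.
Amer. Math. Soc. \textbf{23} (2010), 405--468.

\bibitem[CLS11]{CLS} D.~Cox, J.~Little, and H.~Schenck, \emph{Toric
varieties}, Grad. Stud. Math. \textbf{124}, Amer. Math. Soc., 2011.

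\bibitem[dFKX17]{dFKX} T.~de~Fernex, J.~Koll\'ar, and C.~Xu, \emph{The dual
complex of singularities}, Adv. Stud. Pure Math. \textbf{74} (2017),
arXiv:1212.1675.

\bibitem[Eng26]{Eng} P.~Engel, \emph{Polync varieties and multiparameter
Kulikov models}, arXiv:2601.21871.

\bibitem[FS86]{FS} R.~Friedman and F.~Scattone, \emph{Type III degenerations
of K3 surfaces}, Invent. Math. \textbf{83} (1986), 1--39.

\bibitem[FP97]{FP} W.~Fulton and R.~Pandharipande, \emph{Notes on stable maps
and quantum cohomology}, Proc. Sympos. Pure Math. \textbf{62}, Part 2 (1997),
45--96.

\bibitem[GKS21]{GKS} P.~Gallardo, M.~Kerr, and L.~Schaffler, \emph{Geometric
interpretation of toroidal compactifications of moduli of points in the line
and cubic surfaces}, Adv. Math. \textbf{381} (2021).

\bibitem[KSZ91]{KSZ} M.~Kapranov, B.~Sturmfels, and A.~Zelevinsky,
\emph{Quotients of toric varieties}, Math. Ann. \textbf{290} (1991),
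643--655.

\bibitem[K$^+$92]{K92} J.~Koll\'ar et al., \emph{Flips and abundance for
algebraic threefolds}, Ast\'erisque \textbf{211} (1992).

\bibitem[Kol23]{Kol} J.~Koll\'ar, \emph{Families of varieties of general
type}, Cambridge Univ. Press, 2023.

\bibitem[KM98]{KM} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of
algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem[Loo03]{Loo} E.~Looijenga, \emph{Compactifications defined by
arrangements, II}, Duke Math. J. \textbf{119} (2003), 527--588.

\bibitem[NX16]{NX} J.~Nicaise and C.~Xu, \emph{The essential skeleton of a
degeneration of algebraic varieties}, Amer. J. Math. \textbf{138} (2016),
arXiv:1307.4041.

\bibitem[Pin90]{Pin} R.~Pink, \emph{Arithmetical compactification of mixed
Shimura varieties}, Bonner Math. Schriften \textbf{209}, 1990.

\end{thebibliography}

\end{document}
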